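\documentclass[12pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thmintro}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{\Gamma}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\A}{{\mathcal A}}
\newcommand{\ip}[1]{\langle#1\rangle}

\begin{document}

\title[Baum--Connes for Burnside groups]{Ideal completions and the
Baum--Connes conjecture for free Burnside groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\G$ be a free Burnside group of sufficiently large odd exponent. We
prove that $\G$ has rapid decay, so that its tempered representations are
exactly those with matrix coefficients in a certain ideal of
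$\ell^\infty(\G)$. Using unconditional completions for the hyperbolic groups that
approximate $\G$, we deduce the Baum--Connes conjecture for $\G$ and all its
subgroups. We also prove that $\G$ is exact. The results hold, more
generally, for the Burnside quotients of large odd exponent of any
non-elementary torsion-free hyperbolic group.
\end{abstract}

\maketitle

\section{Introduction}

The free Burnside group $B(m,n)$ is the quotient of the free group of rank
$m\geq2$ by the subgroup generated by all $n$th powers. Novikov and Adian
proved that it is infinite when $n$ is large and odd \cite{NA}, and
Ol'shanskii extended their theorem to the quotients $G/G^n$ of
non-elementary torsion-free hyperbolic groups \cite{Ol}. All these groups are
direct limits of hyperbolic groups. The reduced C$^*$-algebra of a hyperbolic
group is well understood; in particular, its K-theory is given by the
Baum--Connes assembly map
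\[
  \mu\colon K^{\mathrm{top}}_*(\G)\to K_*(C^*_r(\G)),
\]
which is an isomorphism by work of Lafforgue and of Mineyev and Yu
\cite{L2,MY}. Far less is known about the limits.

Indeed, Valette's recent course on the Baum--Connes conjecture records that
for infinite free Burnside groups neither injectivity nor surjectivity of
$\mu$ is known \cite[\S2]{Va}. The closest result is that of Bartels,
Echterhoff and L\"uck, who proved the analogous statement for $\ell^1(\G)$
\cite{BEL}. There are reasons for caution in passing to $C^*_r(\G)$. Limits
of hyperbolic groups can violate the conjecture with coefficients
\cite{HLS}, groups of finite exponent need not be exact \cite{CG}, and a
counterexample to the conjecture without coefficients has been announced
\cite{OA}. We shall prove that, for Burnside groups of large odd exponent,
$\mu$ is nevertheless an isomorphism.

The basic obstacle is that a homomorphism with non-amenable kernel does not
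extend to the reduced C$^*$-algebras. We get around it with unconditional
completions, whose norms can be written using a construction of Brown
and Guentner \cite{BG}, who complete the group ring using the representations
whose matrix coefficients lie in a given ideal of $\ell^\infty(\G)$. Ideals
can be pulled back along any homomorphism, and the homomorphism then does
extend. The price is that an unconditional norm, like an ideal, sees only
absolute values. We must therefore show that temperedness, that is, weak
containment in the regular representation, is purely a matter of size. The
relevant ideal, denoted $D$, consists of the bounded functions whose
$\ell^2$-norm on the ball of radius $r$ grows at most polynomially in $r$.

\begin{thmintro}
Let $G$ be a non-elementary torsion-free hyperbolic group, for example a
free group of finite rank at least two. For every sufficiently large odd $n$,
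the group $\G=G/G^n$ has the following properties:
\begin{enumerate}
\item $\G$ has rapid decay, and a unitary representation of\/ $\G$ is
  tempered if and only if its matrix coefficients belong to $D$;
\item $\G$ and all its subgroups satisfy the Baum--Connes conjecture;
\item $\G$ is exact.
\end{enumerate}
\end{thmintro}

To our knowledge, rapid decay and exactness were also open for these groups.
All three assertions come from one geometric fact,
Theorem~\ref{thm:tower}: one can attach to each pair of points of $\G$ an
`interval' of polynomial size, in such a way that the three intervals of any
triangle meet. Conditions of this kind were used to prove rapid decay by
Chatterji and Ruane \cite{CR} and by Sapir \cite{Sa}; see also \cite{DS}, and
\cite{AD} for infinitely presented classical small cancellation groups. What
is new is the construction of intervals in the presence of infinitely many
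nested scales of relations. For this we use the approach to Burnside groups
of Delzant and Gromov \cite{DG}, as developed by Coulon \cite{Co}. We do not
treat even exponents, nor surjectivity of the assembly map with coefficients.

\section{Ideals and rapid decay}

In this section $\G$ is a countable group with a proper length function
$|\cdot|$. We write $d(x,y)=|x^{-1}y|$, denote closed balls by $B(x,r)$, and
put $B(r)=B(1,r)$. The left regular representation is $\lambda$.

\begin{defn}[\cite{BG}]
Let $H$ be a group and $E$ an algebraic ideal of $\ell^\infty(H)$. A unitary
representation $\pi$ of $H$ is an \emph{$E$-representation} if the functions
$h\mapsto\ip{\pi(h)\xi,\eta}$ lie in $E$ for all $\xi,\eta$ in some dense
subspace. For $f\in\C[H]$, let $\|f\|_E$ be the supremum of $\|\pi(f)\|$ over
these representations. The resulting completion is $C^*_E(H)$.
\end{defn}

\begin{defn}
Let $D\triangleleft\ell^\infty(\G)$ be the ideal of those $\p$ for which
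$\|\p1_{B(r)}\|_2$ is bounded by a polynomial in $r$. If $q\colon H\to\G$ is
a surjective homomorphism, the \emph{pull-back} of $D$ is the ideal
\[
 D_q=\{\,\psi\in\ell^\infty(H) : |\psi|\leq\p\circ q
      \text{ for some nonnegative }\p\in D\,\}.
\]
\end{defn}

We also write $q$ for the induced map of group rings, and $|f|$ for the
pointwise absolute value of $f\in\C[H]$. The next proof is the argument of
Cowling, Haagerup and Howe \cite{CHH}.

\begin{prop}\label{prop:norm}
We have $C^*_D(\G)=C^*_r(\G)$. For every surjection $q\colon H\to\G$ and
every $f\in\C[H]$,
\[
  \|\lambda(qf)\|\leq\|f\|_{D_q}\leq\|\lambda(q|f|)\|.
\]
\end{prop}

\begin{proof}
Finitely supported vectors show that $\lambda\circ q$ is a
$D_q$-representation, which gives the lower bound. Let $\pi$ be any
$D_q$-representation, let $\xi$ belong to the distinguished dense subspace,
and put $h_k=(f^*f)^k$. The support of $q|h_k|$ lies in a ball of radius
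linear in $k$. By Cauchy--Schwarz, there is a polynomial $Q$ such that
\[
  \ip{\pi(h_k)\xi,\xi}\leq Q(k)\,\big\|q|h_k|\big\|_2
  \leq Q(k)\,\|\lambda(q|f|)\|^{2k}.
\]
So the spectral measure of $\pi(f^*f)$ at $\xi$ is supported in
$[0,\|\lambda(q|f|)\|^2]$, and the upper bound follows by density. When $q$
is the identity we may instead use
$\big\||h_k|\big\|_2=\|h_k\|_2\leq\|\lambda(f)\|^{2k}$, and we obtain
$\|f\|_D\leq\|\lambda(f)\|$.
\end{proof}

Thus every $D$-representation is tempered. The converse requires geometry.

\begin{defn}\label{defn:int}
A finitely generated group $\G$, with its word length, has
\emph{polynomial intervals} if there are sets $I(x,y)=I(y,x)\subset\G$ and a
function $p(r)=C(1+r)^s$, with $C,s\geq1$, such that for all $g,x,y,z\in\G$:
\begin{enumerate}
\item $I(gx,gy)=gI(x,y)$;
\item if $d(x,y)\leq r$, then $I(x,y)$ has at most $p(r)$ elements and is
  contained in $B(x,p(r))$;
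\item $I(x,y)\cap I(y,z)\cap I(z,x)\neq\emptyset$.
\end{enumerate}
\end{defn}

Recall that $\G$ has \emph{rapid decay} \cite{Jo} if there is a polynomial
$Q$ such that $\|\lambda(f)\|\leq Q(r)\|f\|_2$ whenever $f$ is supported in
$B(r)$. The following is a variant of the criteria in \cite{CR,Sa}.

\begin{prop}\label{prop:RD}
A group with polynomial intervals has rapid decay. Every matrix coefficient
of each of its tempered representations belongs to $D$.
\end{prop}

\begin{proof}
Let $f_1,f_2,f_3\geq0$ be supported in $B(r)$. Define a matrix $F_j$ by
$F_j(x,y)=f_j(x^{-1}y)$ if $1\in I(x,y)$, and $F_j(x,y)=0$ otherwise. Since
$1\in I(x,xa)$ exactly when $x^{-1}\in I(1,a)$, the Hilbert--Schmidt norm of
$F_j$ is at most $p(r)^{1/2}\|f_j\|_2$. Every triangle has a translate whose
three intervals contain $1$. Hence
\[
 \sum_{abc=1}f_1(a)f_2(b)f_3(c)\leq\operatorname{Tr}(F_1F_2F_3)
 \leq p(r)^{3/2}\|f_1\|_2\|f_2\|_2\|f_3\|_2.
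\]
By duality, $\|f*g\|_2\leq p(2r)^{3/2}\|f\|_2\|g\|_2$ for all $f,g$ supported
in $B(r)$. Apply this repeatedly to the elements $(f^*f)^{2^j}$. As the
canonical trace on $C^*_r(\G)$ is faithful,
\begin{align*}
 \|\lambda(f)\|^2=\lim_{j}\big\|(f^*f)^{2^j}\big\|_2^{2^{-j}}
 &\leq\|f\|_2^2\prod_{j\geq0}p(2^{j+1}r)^{\frac32\cdot2^{-j}}\\
 &\leq C'(1+r)^{3s}\|f\|_2^2.
\end{align*}
This is rapid decay. Finally, if $\p$ is the coefficient of a tempered
representation at two unit vectors, then $|\sum f\p|\leq\|\lambda(f)\|$.
Taking $f=\bar\p1_{B(r)}$ shows that $\p\in D$.
\end{proof}

\section{Direct limits and K-theory}

Following Lafforgue, an \emph{unconditional completion} of $\C[H]$ is its
completion in a submultiplicative norm for which $|f|\leq|g|$ implies
$\|f\|\leq\|g\|$. The basic example is $\ell^1(H)$. Each such algebra $\A$
has an assembly map $K_*^{\mathrm{top}}(H)\to K_*(\A)$. These maps are
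compatible with one another, and with $\mu$, under the continuous
homomorphisms extending the identity of $\C[H]$ \cite{L2}. We shall use three
known results.

\begin{enumerate}
\item[(K1)] If $H$ is a subgroup of a hyperbolic group, the assembly map is
  an isomorphism for every unconditional completion of $\C[H]$
  \cite{L2,MY}.
\item[(K2)] If $\Lambda$ is a subgroup of a direct limit of hyperbolic
  groups, with connecting maps not necessarily injective, the assembly map
  for $\ell^1(\Lambda)$ is an isomorphism \cite{BEL}.\footnote{The assembly
  maps of \cite{BEL} are those of Davis and L\"uck. For the identification
  with the usual Baum--Connes map, see \cite{Kr}.}
\item[(K3)] If $\Lambda$ has rapid decay, then for large $t$ the space
  \[
    H^t(\Lambda)=\{\,f:(1+|\cdot|)^tf\in\ell^2(\Lambda)\,\}
  \]
  is a Banach algebra, continuously embedded as a dense, inverse-closed
  subalgebra of $C^*_r(\Lambda)$ \cite{L1}.
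\end{enumerate}

We also use two standard properties of K-theory \cite{Bl}. It commutes with
inductive limits of Banach algebras along contractive maps, and a continuous
inclusion of unital Banach algebras with dense, inverse-closed image induces
an isomorphism.

\begin{thm}\label{thm:BC}
Let $\G$ be the direct limit of a sequence of surjections
$G_0\to G_1\to\cdots$ of hyperbolic groups. If\/ $\G$ has rapid decay, then
every subgroup of\/ $\G$ satisfies the Baum--Connes conjecture.
\end{thm}

\begin{proof}
Let $\Lambda\subset\G$ be a subgroup; it has rapid decay for the restricted
length. Let $\Lambda_i$ be its preimage in $G_i$, let
$q_i\colon\Lambda_i\to\Lambda$ be the natural map, and let
$D_i\triangleleft\ell^\infty(\Lambda_i)$ be the pull-back of the ideal $D$ of
$\Lambda$. By Proposition~\ref{prop:norm},
\[
  \|f\|_i:=\big\||f|\big\|_{D_i}=\|\lambda(q_i|f|)\|
  \qquad(f\in\C[\Lambda_i]).
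\]
The norm of a matrix with nonnegative entries is monotone in the entries, so
this defines an unconditional completion $\A_i$ of $\C[\Lambda_i]$. In the
same way, let $\A$ be the completion of $\C[\Lambda]$ in the norm
$\big\||f|\big\|_D=\|\lambda(|f|)\|$.

For any homomorphism $\theta$ we have $|\theta f|\leq\theta|f|$, with
equality if $\theta$ is injective on the support of $f$. So the maps
$\A_i\to\A_{i+1}\to\A$ are contractive. If $f\in\C[\Lambda_i]$ has image
$f_j$ in $\C[\Lambda_j]$, then for large $j$ the map $q_j$ is injective on
the support of $f_j$, and $\|f_j\|_j=\|q_if\|_{\A}$. Hence
$\A=\varinjlim\A_i$. For the same reason
$\ell^1(\Lambda)=\varinjlim\ell^1(\Lambda_i)$.

Now factor $\mu$ as
\[
 K_*^{\mathrm{top}}(\Lambda)\to K_*(\ell^1(\Lambda))\to K_*(\A)
 \to K_*(C^*_r(\Lambda)).
\]
The first arrow is an isomorphism by (K2). The second is the limit of the
maps $K_*(\ell^1(\Lambda_i))\to K_*(\A_i)$, which are isomorphisms by (K1).
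For the third, note that $f$ and $|f|$ have the same norm in $H^t(\Lambda)$.
Thus the inclusion in (K3) factors continuously as
$H^t(\Lambda)\to\A\to C^*_r(\Lambda)$. Being inverse-closed in
$C^*_r(\Lambda)$, the algebra $H^t(\Lambda)$ is inverse-closed in $\A$. It is
dense in both, so both inclusions induce isomorphisms on K-theory, and the
third arrow is an isomorphism too.
\end{proof}

\begin{rem}[The C$^*$-algebraic limit]
The ideal completions $C^*_{D_i}(\Lambda_i)$ themselves form an inductive
system, by the functoriality proved in \cite{BG}. Its limit is
$C^*_r(\Lambda)$. Indeed, with $f$ as above and $h=q_i(f^*f)$,
Proposition~\ref{prop:norm} and rapid decay give
\[
 \|\lambda(h)\|^k\leq\lim_j\|f_j\|_{D_j}^{2k}\leq\|\lambda(|h^k|)\|
 \leq Q(k)\|\lambda(h)\|^k
\]
for a polynomial $Q$. Take $k$th roots and let $k\to\infty$.
\end{rem}

\section{Exactness}

A finitely generated group is exact if and only if its Cayley graph has Yu's
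property A \cite{HR,Oz}. By a theorem of Elek \cite{El}, a graph of bounded
degree has property A provided it is \emph{uniformly locally amenable}. This
means that for each $\eta>0$ there is $T$ such that every nonempty finite
subgraph $Z$ contains a nonempty set $E$ of at most $T$ vertices, joined to
the rest of $Z$ by at most $\eta|E|$ edges of $Z$.

\begin{thm}\label{thm:exact}
A group with polynomial intervals is exact.
\end{thm}

\begin{proof}
Let $e$ be the degree of the Cayley graph, and let $Z$ be a nonempty finite
subgraph, with Laplacian $\Delta$. The operator $P=1-\Delta/(2e)$ on
$\ell^2(Z)$ is positive, has norm one, and has nonnegative entries. Let
$\nu(t)$ be the largest norm of a compression $P_B=1_BP1_B$, where $B$ is a
ball of radius $t$ in $\G$. We claim that
\begin{equation}\label{eq:local}
  \nu(t^2)^k\leq p(t^2)\,\nu(t)^k\qquad\text{whenever }p(k)+k\leq t.
\end{equation}
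Fix $B=B(z,t^2)$, and for $c\in\G$ put
\[
  U_c=\{\,x\in B\cap B(c,p(k)) : c\in I(z,x)\,\}.
\]
Each point lies in at most $p(t^2)$ of these sets. If $x,y\in B$ and
$d(x,y)\leq k$, then $x,y\in U_c$ for any $c$ common to the three intervals
of the triangle $x,y,z$. A path of length $k$ starting in $U_c$ stays in
$B(c,t)$. So, for $\xi\geq0$,
\[
 \ip{P_B^k\xi,\xi}\leq\sum_c\ip{P^k1_{U_c}\xi,1_{U_c}\xi}
 \leq\nu(t)^k\sum_c\|1_{U_c}\xi\|^2\leq p(t^2)\nu(t)^k\|\xi\|^2,
\]
which proves \eqref{eq:local}.

For large $t$ we may take $k=\lfloor t^{1/(2s)}\rfloor$. Put $t_j=t^{2^j}$.
Since $Z$ is finite, $\nu(t_j)=1$ for large $j$, and iteration gives
\[
 -\log\nu(t)\leq\sum_{j\geq0}
 \frac{\log p(t_j^2)}{\lfloor t_j^{1/(2s)}\rfloor}.
\]
The right side is independent of $Z$ and tends to zero as $t\to\infty$.

Choose a unit vector $\xi\geq0$, supported in a ball of radius $t$, with
$\ip{P\xi,\xi}=\nu(t)$. Summing over the edges of $Z$ and using
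Cauchy--Schwarz,
\[
 \sum_{\{x,y\}}|\xi(x)^2-\xi(y)^2|\leq\big(2e\ip{\Delta\xi,\xi}\big)^{1/2}
 =2e\sqrt{1-\nu(t)}.
\]
Hence some nonempty level set $E=\{\xi^2>u\}$, $u>0$, has at most
$2e\sqrt{1-\nu(t)}\,|E|$ boundary edges in $Z$. It has at most $|B(t)|$
elements, so Elek's theorem applies.
\end{proof}

\section{Towers of hyperbolic spaces}

We now construct intervals, in a setting that isolates the features of
Burnside groups we need. A geodesic space is \emph{$\delta$-hyperbolic} if
each side of a geodesic triangle lies within $\delta$ of the union of the
other two. Each side of a quadrilateral then lies within $2\delta$ of the
union of the other three. Fix $\delta>0$ and an integer $n\geq1$, and fix
positive constants satisfying
\begin{equation}\label{eq:const}
 \ell=77\delta+2\exp(76\delta),\qquad \rho\geq300\ell,\qquad
 \e\leq\frac{\delta}{2\rho}.
\end{equation}

Suppose a group $G_i$ acts isometrically on a space $X_i$ with base point
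$o_i$. When measuring distances we identify $g\in G_i$ with $go_i$. We write
$d_i$ for the metric, and $|g|_i=d_i(1,g)$. A set is \emph{$t$-connected} if
any two of its elements are joined by a chain in the set with steps of length
at most $t$.

\begin{defn}\label{defn:tower}
A \emph{tower} is a sequence of surjections $\theta_i\colon G_{i-1}\to G_i$,
$i\geq1$, together with isometric actions of the $G_i$ on pointed
$\delta$-hyperbolic spaces $X_i$, subject to the following conditions.
\begin{enumerate}
\item[(T1)] $G_0$ has a finite generating set $S$ with $|s|_0\leq\delta$ for
  $s\in S$. The sets $\{g:|g|_0\leq t\}$ are finite, and every point of $X_0$
  is within $\delta$ of $G_0$.
\item[(T2)] $|\theta_i(g)|_i\leq\e|g|_{i-1}$ for all $g\in G_{i-1}$.
\item[(T3)] $\theta_i$ has a section $\sigma_i$ over
  $\{g\in G_i:|g|_i\leq3\ell\}$ such that
  \[
    |g|_i\leq\e\,|\sigma_i(g)|_{i-1}\leq\exp(|g|_i).
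  \]
  It satisfies $\sigma_i(gh)=\sigma_i(g)\sigma_i(h)$ whenever all three terms
  are defined, and $\sigma_i(\theta_i(g))=g$ whenever $|g|_{i-1}\leq\delta$.
\item[(T4)] For $i\geq1$ there is an invariant set $V_i\subset X_i$ of
  \emph{apices}. The open balls of radius $\rho$ about them, called
  \emph{cones}, are disjoint from one another and from $G_i$. Every point
  outside the cones is within $\delta$ of $G_i$.
\item[(T5)] Each apex $v$ has a $3\delta$-connected set $C_v\subset G_i$ of
  at most $n$ elements, with $C_{gv}=gC_v$. Every $z$ in the cone about $v$
  satisfies $d_i(z,C_v)\leq\rho-d_i(z,v)+2\delta$.
\end{enumerate}
\end{defn}

\begin{thm}\label{thm:tower}
The direct limit of a tower has polynomial intervals.
\end{thm}

No bound on the number of elements in a ball of $(G_i,d_i)$ is assumed, so a
neighborhood of a geodesic will not serve as an interval. Instead we descend
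the tower. At each level we replace each side of a triangle by at most four
points near its center, taken from a list of bounded length that depends on
that side alone.

For $x,y\in G_i$ choose a geodesic $[x,y]$ in $X_i$. When $i\geq1$, its
\emph{sample points} are its two ends and the interior points whose distance
from $x$ is a multiple of $\delta$. We assign \emph{markers} to them as
follows. The ends receive $x$ and $y$. A sample point in the cone about $v$
receives all of $C_v$. Any other sample point receives one element of $G_i$
within $\delta$ of it. We make all these choices for $x=1$ and then
translate, so that they are equivariant.

For a finite set $F\subset G_i$, let the \emph{hull} $H(F)$ be the union of
the geodesics $[x,y]$ with $x,y\in F$, and let $M(F)$ be the set of all their
markers. Call $F$ \emph{small} if $1\leq|F|\leq4$ and its diameter is at most
$R=\exp(3\ell)/\e$. For small $F$,
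\[
  |M(F)|\leq N:=16n(R/\delta+2),
\]
and this bound is independent of $i$.

\begin{lem}\label{lem:hull}
Let $F\subset G_i$ be finite and nonempty.
\begin{enumerate}
\item A geodesic whose ends are within $t$ of $H(F)$ stays within
  $t+4\delta$ of $H(F)$.
\end{enumerate}
Suppose also that $i\geq1$, and call a point $z$ \emph{deep} if
$d_i(z,v)<\rho-12\delta$ for some apex $v$.
\begin{enumerate}
\setcounter{enumi}{1}
\item Let $z$ be within $11\delta$ of $H(F)$. If $z$ is deep, with apex $v$,
  then $C_v\subset M(F)$. Otherwise $z$ is within $38\delta$ of $M(F)$.
\item $M(F)$ is $7\delta$-connected, and $M(F)=F$ if $F$ has diameter less
  than $\delta$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) If $u\in[x,y]$ and $u'\in[x',y']$, the quadrilateral $u,x,x',u'$ shows
that a geodesic from $u$ to $u'$ stays within $2\delta$ of $H(F)$. A second
quadrilateral gives the general case.

(2) There is a sample point $u$ within $12\delta$ of $z$. If $z$ is deep,
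then $u$ lies in the cone about $v$, so $C_v\subset M(F)$. If not, then $u$
is at distance at least $\rho-24\delta$ from every apex. By (T4) and (T5), it
is within $26\delta$ of one of its markers.

(3) The markers of a single sample point form a $3\delta$-connected set. Two
consecutive sample points in the same cone have the same markers. If they are
not in the same cone, each is at distance at least $\rho-\delta$ from every
apex, and so within $3\delta$ of one of its markers. This gives
connectedness. A geodesic shorter than $\delta$ has no interior sample point,
which gives the last assertion.
\end{proof}

Let $E\subset G_i$ have diameter at most $3\ell$. A \emph{lift} of $E$ is a
section $x\mapsto\tilde x$ of $\theta_i$ over $E$ such that
$\tilde x^{-1}\tilde y=\sigma_i(x^{-1}y)$ for all $x,y\in E$. By (T3), lifts
exist and are unique up to left translation by $\ker\theta_i$. They restrict
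to lifts of subsets, and they satisfy
\begin{equation}\label{eq:lift}
  d_i(x,y)\leq\e\,d_{i-1}(\tilde x,\tilde y)\leq\exp(d_i(x,y)).
\end{equation}
In particular, the image $\widetilde E$ is small if $1\leq|E|\leq4$.

The sides of a triangle meet in pairs. The following weaker relation is the
one that survives the descent.

\begin{defn}
Finite sets $F,F'\subset G_i$ are \emph{linked} if either
$F\cap F'\neq\emptyset$, or there are two points of $X_i$, at least $2\ell$
apart, each of which is within $2\delta$ of both $H(F)$ and $H(F')$.
\end{defn}

\begin{lem}\label{lem:center}
If $F_1,F_2,F_3\subset G_i$ are pairwise linked, then some point of $X_i$ is
within $7\delta$ of all three hulls.
\end{lem}

\begin{proof}
For each pair choose a point within $2\delta$ of both hulls, and form a
geodesic triangle on these three points. By Lemma~\ref{lem:hull}(1), its
sides lie within $6\delta$ of $H(F_1)$, $H(F_2)$ and $H(F_3)$, respectively.
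One side is covered by the closed $\delta$-neighborhoods of the other two.
Being connected, it has a point in both.
\end{proof}

\begin{lem}\label{lem:descent}
Let $i\geq1$, and let $F_1,F_2,F_3\subset G_i$ be pairwise linked. There are
sets $E_k\subset M(F_k)$, with $1\leq|E_k|\leq4$, such that
$E=E_1\cup E_2\cup E_3$ has diameter at most $3\ell$ and, under a lift of
$E$, the sets $\widetilde E_1,\widetilde E_2,\widetilde E_3\subset G_{i-1}$
are pairwise linked.
\end{lem}

\begin{proof}
Let $c$ be the point given by Lemma~\ref{lem:center}. If $c$ is deep, with
apex $v$, then $C_v$ is contained in all three sets $M(F_k)$. We then take
$E_1=E_2=E_3=\{g\}$ for any $g\in C_v$.

Assume that $c$ is not deep. For each of the three pairs $\{j,k\}$ we shall
place one or two elements in each of $E_j$ and $E_k$. Since $F_j$ and $F_k$
are linked, there is a point $z$, within $2\delta$ of both hulls, such that
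either $z\in F_j\cap F_k$ or $d_i(c,z)\geq\ell$. Let $\gamma$ be the initial
segment of length $\min(\ell,d_i(c,z))$ of a geodesic from $c$ to $z$. It
stays within $11\delta$ of both hulls, so Lemma~\ref{lem:hull}(2) applies to
each of its points, for both $F_j$ and $F_k$. There are three cases.

\smallskip
\emph{Case 1: $\gamma$ contains a deep point, with apex $v$.} Then
$C_v\subset M(F_j)\cap M(F_k)$. As $c$ is not deep, some point of $\gamma$ is
at distance exactly $\rho-12\delta$ from $v$. By (T5), it is within
$14\delta$ of an element of $C_v$. Place that element in both $E_j$ and
$E_k$.

\smallskip
\emph{Case 2: $\gamma$ has no deep point and is shorter than $\ell$.} Then
$z\in F_j\cap F_k$. Place $z$ in both $E_j$ and $E_k$.

\smallskip
\emph{Case 3: $\gamma$ has no deep point and has length $\ell$.} Choose
$x\in M(F_j)$ and $x'\in M(F_k)$ within $38\delta$ of $c$. Choose
$y\in M(F_j)$ and $y'\in M(F_k)$ within $38\delta$ of the other end of
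$\gamma$. Place $x,y$ in $E_j$ and $x',y'$ in $E_k$.

\smallskip
Every chosen element is within $\ell+38\delta$ of $c$, so $E$ has diameter at
most $2\ell+76\delta\leq3\ell$. Fix a lift of $E$. In Cases 1 and 2 the sets
$\widetilde E_j$ and $\widetilde E_k$ meet. In Case 3, put
$b=\exp(76\delta)$. By \eqref{eq:lift} and \eqref{eq:const},
\[
 d_{i-1}(\tilde x,\tilde x'),\ d_{i-1}(\tilde y,\tilde y')\leq\frac b\e,
 \qquad
 d_{i-1}(\tilde x,\tilde y)\geq\frac{\ell-76\delta}{\e}
 =\frac{2b+\delta}{\e}.
\]
The points of $[\tilde x,\tilde y]$ at distance at least $b/\e+3\delta$ from
both ends form a segment of length at least
$\delta/\e-6\delta\geq2\rho-6\delta\geq2\ell$. In the quadrilateral
$\tilde x,\tilde y,\tilde y',\tilde x'$, these points are at least $3\delta$
from the two short sides. They are therefore within $2\delta$ of
$[\tilde x',\tilde y']$, and $\widetilde E_j$ and $\widetilde E_k$ are
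linked.
\end{proof}

For small $F\subset G_i$, define $I_i(F)\subset G_i$ recursively by
\[
 I_0(F)=\{\,g\in G_0:d_0(g,H(F))\leq8\delta\,\},\qquad
 I_i(F)=\bigcup_E\theta_i\big(I_{i-1}(\widetilde E)\big).
\]
Here $E$ runs over the subsets of $M(F)$ with $1\leq|E|\leq4$ and diameter at
most $3\ell$. By induction, $I_i$ does not depend on the choice of lifts and
satisfies $I_i(gF)=gI_i(F)$. It is also monotone in $F$.

\begin{prop}\label{prop:levels}
There is a constant $C_0$ such that the following hold for every $i\geq0$.
\begin{enumerate}
\item If $F\subset G_i$ is small, then $|I_i(F)|\leq C_0N^{4i}$, and
  $F\cup I_i(F)$ has diameter at most $C_0(N+2)^i$ in the word metric defined
  by $S$.
\item If $F_1,F_2,F_3\subset G_i$ are small and pairwise linked, then the
  three sets $I_i(F_k)$ have a common element.
\end{enumerate}
\end{prop}

\begin{proof}
(1) By (T1), $G_0$ has finitely many small sets up to translation, and each
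$I_0(F)$ is finite. This provides $C_0$. The union defining $I_i(F)$ has at
most $N^4$ terms, which gives the first bound. Let $w=C_0(N+2)^{i-1}$ and
assume the second bound at level $i-1$. Two elements of $G_i$ with
$d_i(x,y)\leq7\delta$ lift to a small set, so their word distance is at most
$w$. By Lemma~\ref{lem:hull}(3), the word diameter of $M(F)\supset F$ is at
most $Nw$. Every element of $I_i(F)$ is within word distance $w$ of $M(F)$,
and the bound $(N+2)w$ follows.

(2) For $i=0$, take an element of $G_0$ within $\delta$ of the point given by
Lemma~\ref{lem:center}. For $i\geq1$, apply Lemma~\ref{lem:descent}. By
induction the sets $I_{i-1}(\widetilde E_k)$ have a common element, and its
image under $\theta_i$ lies in every $I_i(F_k)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
Let $\G$ be the direct limit, with the word metric $d$ defined by $S$. Given
$x,y\in\G$, choose preimages $x_0,y_0\in G_0$, and let $x_i,y_i$ be their
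images in $G_i$. By (T2), $d_i(x_i,y_i)$ decreases to zero. Once
$d_{i-1}(x_{i-1},y_{i-1})<\delta$, we have $M(\{x_i,y_i\})=\{x_i,y_i\}$, and
by (T3) this set lifts to $\{x_{i-1},y_{i-1}\}$. Monotonicity then gives
\[
  I_i(\{x_i,y_i\})=\theta_i\big(I_{i-1}(\{x_{i-1},y_{i-1}\})\big).
\]
So the image of $I_i(\{x_i,y_i\})$ in $\G$ is the same for every $i$ with
$d_i(x_i,y_i)<\delta$. Call it $I(x,y)$. It does not depend on the preimages,
because any two choices agree in $G_i$ for large $i$. It is symmetric and
equivariant.

If $d(x,y)\leq r$, we may choose the preimages with
$d_0(x_0,y_0)\leq\delta r$. Then $I(x,y)$ can be computed at the first level
$i$ with $\e^ir<1$. This level is at most $1+\log(1+r)/\log(1/\e)$, so both
bounds in Proposition~\ref{prop:levels}(1) are polynomial in $r$.

Finally, let $x,y,z\in\G$. For large $i$ the sets $\{x_i,y_i\}$,
$\{y_i,z_i\}$ and $\{z_i,x_i\}$ have diameter less than $\delta$, and they
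meet in pairs. By Proposition~\ref{prop:levels}(2), the three intervals have
a common element.
\end{proof}

\section{Burnside groups}

It remains to extract a tower from the work of Delzant and Gromov \cite{DG}.
We follow Coulon's account \cite{Co}; a summary may be found in \cite{CS}.

The \emph{cone-off} $\dot X$ of radius $\rho$ of a hyperbolic space $(X,d)$,
along a suitable family of quasi-convex subsets $Y$, is obtained by attaching
each cone $Y\times[0,\rho]/(Y\times\{0\})$ along its base $Y\times\{\rho\}$.
We need three properties of its metric $\dot d$ \cite[\S\S4--5]{Co}. The
radial segments $\{y\}\times[0,\rho]$ are geodesics. The open ball of radius
$\rho$ about an apex is the cone minus its base. Lastly, for $x,x'\in X$,
\begin{equation}\label{eq:cone}
\begin{gathered}
 \dot d(x,x')\leq d(x,x'),\\
 d(x,x')\leq\pi\sinh\big(\dot d(x,x')/2\big)
 \quad\text{if }\dot d(x,x')<2\rho.
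\end{gathered}
\end{equation}

The next statement records the construction by which $G/G^n$ is shown to be
infinite in \cite[\S6]{Co}. Its last item comes from the results on rotation
families in \cite[\S3]{Co}.

\begin{thm}[Delzant--Gromov, Coulon]\label{thm:DGC}
There are absolute constants $\delta,a,\rho_0>0$ with the following property.
Let $G$ be a non-elementary torsion-free hyperbolic group, let
$\rho\geq\rho_0$, and let $\e_0>0$. For every sufficiently large odd $n$
there are $\e\in(0,\e_0]$ and surjections $G=G_0\to G_1\to\cdots$ with direct
limit $G/G^n$, such that:
\begin{enumerate}
\item Each $G_i$ acts properly and cocompactly by isometries on a proper
  geodesic $\delta$-hyperbolic space $X_i$. The space $X_0$ is a Cayley graph
  of $G$, scaled so that its edges have length at most $\delta$.
\item For each $i$ there is a conjugation-invariant set of elements
  $h\in G_i$, of infinite order and translation length at most $a$. Each has
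  a \emph{cylinder} $Y_h\subset X_i$, depending equivariantly on
  $\langle h\rangle$. The cylinder has stabilizer $\langle h\rangle$, and is
  within Hausdorff distance $a$ of a geodesic joining the fixed points of $h$
  at infinity.
\item Let $K_i$ be the subgroup generated by the powers $h^n$ of these
  elements, and let $\dot X_i$ be the cone-off of radius $\rho$ of the
  rescaled space $\e X_i$ along their cylinders. Then $G_{i+1}=G_i/K_i$ and
  $X_{i+1}=\dot X_i/K_i$.
\item $K_i$ acts freely on $X_i$. For $x\in X_i$, the quotient map carries
  the open ball of radius $\rho/20$ about $x$ in $\dot X_i$ isometrically
  onto the corresponding ball of $X_{i+1}$.
\end{enumerate}
\end{thm}

\begin{rem}[The constants]
In the induction of \cite{Co}, the radius of the cones is set equal to the
threshold $\rho_0$ of the small cancellation theorem. That theorem holds for
all larger radii, with the same hyperbolicity constant, so the threshold may
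be raised at will. This affects how large $n$ must be. For a fixed radius,
the scaling factor $\e$ may be taken to be a constant multiple of $n^{-1/2}$,
the same at every step.
\end{rem}

\begin{prop}\label{prop:burnside}
Let $G$ be a non-elementary torsion-free hyperbolic group. For every
sufficiently large odd $n$, the group $G/G^n$ is the direct limit of a tower
of hyperbolic groups.
\end{prop}

\begin{proof}
An element $h$ as in Theorem~\ref{thm:DGC}(2) moves the points of a geodesic
joining its fixed points by an amount bounded in terms of $a$ and $\delta$,
and its orbits run from one end of that geodesic to the other. So there is an
absolute constant $a'$ such that $h$ moves each point of $Y_h$ by at most
$a'$, and every $\langle h\rangle$-orbit in $Y_h$ is $a'$-dense in $Y_h$.
Define $\ell$ by \eqref{eq:const}, and apply the theorem with
\[
 \rho=\max(\rho_0,300\ell),\qquad
 \e_0=\min\Big(\frac{\delta}{2\rho},\frac{\delta}{a'}\Big).
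\]
Let $o_0$ be the identity vertex of $X_0$, and let $o_{i+1}$ be the image of
$o_i$. The groups $G_i$ are hyperbolic. Condition (T1) is clear, and (T2)
follows from the first inequality in \eqref{eq:cone}.

We check (T3). By Theorem~\ref{thm:DGC}(4), no nontrivial element of $K_i$
moves $o_i$ by less than $\rho/20$ in $\dot X_i$. Moreover, every
$g\in G_{i+1}$ with $|g|_{i+1}\leq\rho/100$ has a preimage $\sigma(g)$ with
$\dot d(o_i,\sigma(g)o_i)=|g|_{i+1}$. This is the only preimage that moves
$o_i$ by at most $\rho/50$ in $\dot X_i$. Uniqueness gives the two identities
in (T3). The inequalities follow from \eqref{eq:cone}, applied to $\e X_i$,
because $\pi\sinh(t/2)\leq\exp(t)$ for $t\geq0$.

Let $V_{i+1}$ be the image of the set of apices of $\dot X_i$. The open balls
of radius $\rho$ about these points are the images of the cones minus their
bases. They are disjoint, and their complement is the image of $X_i$. Suppose
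that every point of $X_i$ is within $2\rho$ of $G_i$, as is true for $i=0$.
Then every point of the image of $X_i$ is within $2\rho\e\leq\delta$ of
$G_{i+1}$, and every point of $X_{i+1}$ is within $\rho+\delta\leq2\rho$ of
$G_{i+1}$. By induction, (T4) holds.

For (T5), choose one apex $v$ from each orbit in $V_{i+1}$, and suppose it
comes from the cylinder $Y_h$. Its stabilizer is the image of
$\langle h\rangle$, which has at most $n$ elements. Choose $y\in Y_h$, and
$g\in G_i$ within $2\rho$ of $y$ in $X_i$. Let $C_v$ be the image of
$\langle h\rangle g$ in $G_{i+1}$. This set is invariant under the stabilizer
of $v$, so the definition extends equivariantly to all apices. The images of
$h^jg$ and $h^{j+1}g$ are at most $\e(4\rho+a')\leq3\delta$ apart, so $C_v$
is $3\delta$-connected. A point $z$ of the cone about $v$ is joined to the
image of $Y_h$ by a radial segment of length $\rho-d_{i+1}(z,v)$. Every point
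of that image is within $\e(a'+2\rho)\leq2\delta$ of $C_v$, as required.
\end{proof}

\begin{proof}[Proof of the Theorem]
By Proposition~\ref{prop:burnside} and Theorem~\ref{thm:tower}, the group
$\G=G/G^n$ is a direct limit of hyperbolic groups and has polynomial
intervals. Assertion (1) follows from Propositions~\ref{prop:norm} and
\ref{prop:RD}, assertion (2) from Theorem~\ref{thm:BC}, and assertion (3)
from Theorem~\ref{thm:exact}.
\end{proof}

We end with three consequences.

\begin{cor}
Let $\G=G/G^n$ be as in the Theorem.
\begin{enumerate}
\item $\G$ embeds coarsely in a Hilbert space.
\item The Baum--Connes assembly map of\/ $\G$ is injective with coefficients
  in any separable $\G$-\emph{C}$^*$-algebra.
\item The canonical trace of every projection in $C^*_r(\G)$ belongs to
  $\mathbb Z[1/n]$.
\end{enumerate}
\end{cor}

\begin{proof}
The first two statements hold for every finitely generated group with
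property A \cite{Yu,HR,Hi}. By \cite{Lu}, surjectivity of $\mu$ implies that
the traces of projections lie in the ring obtained from $\mathbb Z$ by
inverting the orders of the finite subgroups of $\G$. Every prime dividing
one of these orders divides $n$.
\end{proof}

\end{document}
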